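\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}

\newcommand{\E}[1]{\mathbb{E}\left[#1\right]}
\renewcommand{\P}[1]{\mathbb{P}\left(#1\right)}
\newcommand{\I}[1]{\mathbb{I}\left(#1\right)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\alg}{\mathrm{ALG}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{\Large Online Stochastic Matching:\\ The Optimal Ratio in Polynomial Time, with Edge Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online stochastic matching, in which balls drawn independently from a known distribution must be assigned to bins as they arrive. Manshadi, Oveis Gharan and Saberi gave a $0.702$-competitive algorithm for arbitrary arrival rates. D\"utting, Feldman and Molina recently showed that the optimal ratio is $1-e^{1-e}\approx 0.8206$, by a policy that does not run in polynomial time and does not handle edge weights.

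We give a polynomial-time algorithm with the optimal ratio $1-e^{1-e}$. It achieves this ratio even with arbitrary edge weights under free disposal. The best polynomial-time ratio without weights was $0.716$, and the best ratio of any algorithm with free disposal was $0.706$. The main idea is to give every bin a capacity that grows with time and drops to zero when the bin is used, in such a way that the capacities remain independent exponential variables.

For edge weights without free disposal, we give a polynomial-time algorithm with ratio $0.7$. The previous ratio was $0.662$, and no algorithm can achieve $0.703$.
\end{abstract}

\section{Introduction}

We consider a standard model of online advertising. A bipartite graph $G(Y,Z,E)$ joins a set $Y$ of ball types to a set $Z$ of bins. A sequence of $b$ balls arrives, and their types are independent samples from a known distribution. Each ball must at once be placed in an adjacent empty bin or dropped. An algorithm is judged by comparing the expected size of its matching with that of the best matching in hindsight. In the weighted problem, placing a ball of type $y$ in bin $z$ earns $w_{yz}$. Under \emph{free disposal}, the usual assumption for display ads \cite{FKMMP}, a bin may receive several balls and keeps the heaviest. As is customary, we quote ratios in the limit of large $b$.

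Manshadi, Oveis Gharan and Saberi \cite{MOS} were the first to beat $1-1/e$ for arbitrary arrival rates. Their algorithm runs in polynomial time and has ratio $0.702$. The optimal ratio of the unweighted problem is now known to be
\[
\Gamma:=1-e^{1-e}=0.8206\ldots
\]
The upper bound is due to Chierichetti, Giacchini, Panconesi and Vattani \cite{CGPV}, and the matching lower bound to D\"utting, Feldman and Molina \cite{DFM}. The lower bound is information-theoretic: the best ratio known in polynomial time has remained $0.716$ \cite{HSY}. It also does not extend to edge weights, because it controls how often a bin is filled but not which ball fills it.

Our main result removes both limitations. We give a \emph{polynomial-time algorithm with ratio $\Gamma$ for edge-weighted matching with free disposal} (Theorem~\ref{thm:main}). Free disposal makes no difference when the weight depends only on the bin, so this includes the unweighted and vertex-weighted problems. The ratio is optimal for all three.

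We start from an identity of \cite{DFM}. Under Poisson arrivals, the expected offline optimum equals the expected value of a transportation problem whose supplies are the arrival rates and whose bin capacities are independent exponential variables. We turn this static identity into a stationary process. Every bin has a capacity $x$ that grows at rate $1+x$. An arriving ball is routed according to the transportation problem for the current capacities, and the bin that receives it has its capacity reset to zero. With some additional resets, the capacities are independent and exponential at every moment. The algorithm therefore routes weight at exactly the rate of the offline optimum. A bin that has just been used has little capacity, so it is unlikely to be used again soon. The constant $\Gamma$ is the probability that a ball arriving at a uniformly random time is followed by no reset of its bin.

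Without free disposal the ratio $\Gamma$ is out of reach, since no algorithm achieves $0.703$ \cite{HSY}. For this problem we give a second polynomial-time algorithm, with ratio $0.7$ (Theorem~\ref{thm:nodisposal}). It reduces an arbitrary graph to a deterministic scheduling problem for one bin. This narrows the range for the optimal ratio from $[0.662,0.703]$ to $[0.700,0.703]$, but does not close it.

\subsection{Related Work}

Karp, Vazirani and Vazirani \cite{KVV} proved that $1-1/e$ is the optimal ratio for adversarial arrivals. Feldman, Mehta, Mirrokni and Muthukrishnan \cite{FMMM} introduced the stochastic model and obtained $0.67$ for integral rates, which was eventually improved to $0.7299$ \cite{BSSX}. For arbitrary rates, the ratio $0.702$ of \cite{MOS} was raised to $0.706$ by Jaillet and Lu \cite{JL}, to $0.711$ by Huang and Shu \cite{HS}, and to $0.716$ by Huang, Shu and Yan \cite{HSY}. The last result allows vertex weights. The same paper gives $0.706$ for edge weights with free disposal. Without free disposal, Yan \cite{Yan1} obtained $0.645$ by a multistage algorithm that drops some early balls. This was improved to $0.650$ \cite{FQWZ} and then to $0.662$ \cite{Yan2}.

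The work closest to ours is \cite{DFM}. The identity mentioned above is theirs, including its weighted form (Theorem~\ref{thm:duality}), and they propose it as a route to weighted matching. Their policy fixes a hidden exponential size for each bin and follows the conditional expectation of an offline allocation given the history. Its guarantee holds bin by bin, so it also covers vertex weights. The equation $x'=1+x$ appears in their analysis as a bound on the service that a bin has received. Our second algorithm borrows their description of an empty bin, as service received plus a fresh exponential. The stationary process of Section~\ref{sec:disposal} and the reduction to one bin in Section~\ref{sec:nodisposal} are, as far as we know, new.

Making a recently chosen bin less likely to be chosen again is a familiar idea from online correlated selection \cite{FHTZ,BC}, which was developed for adversarial arrivals. Finally, Teng and Yang \cite{TY} showed that approximating the optimal online policy is APX-hard. Thus a polynomial-time ratio of $\Gamma$ cannot be obtained by approximating that policy arbitrarily well, unless $\mathrm{P}=\mathrm{NP}$.

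\section{Problem Definition}

An instance consists of a bipartite graph $G(Y,Z,E)$ with $n=|Z|$ bins, weights $w_{yz}\ge0$ on the edges, and rates $r_y>0$ with $\sum_y r_y=b$. In the \emph{known distribution model}, exactly $b$ balls arrive, and each independently has type $y$ with probability $r_y/b$. In the \emph{Poisson model}, the balls of each type $y$ arrive by an independent Poisson process of rate $r_y$ during $[0,1]$. We write $\alg$ for the total weight kept by the algorithm and $\opt$ for the maximum weight of a matching between the arrived balls and the bins. The competitive ratio is $\E{\alg}/\E{\opt}$. In running times, an operation on real numbers or a sample from an explicit one-dimensional distribution counts as one step.

It is enough to work in the Poisson model. Reductions of the following kind appear in \cite{HS,Yan2,DFM}.

\begin{proposition}\label{prop:transfer}
With or without free disposal, an algorithm with ratio $c\le1$ in the Poisson model can be simulated in the known distribution model with ratio at least $c-b^{-1/2}$.
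\end{proposition}

\begin{proof}
Generate in advance the points of a Poisson process of rate $b$ on $[0,1]$, and let $K$ be their number. Choose a uniformly random subset of $\min(K,b)$ of them. Run the Poisson algorithm, giving it the next real ball at each chosen point and an independently sampled fake ball at every other point. Copy its decisions on the real balls, and drop any real balls that remain. Given $K$, the chosen subset is independent of the run. Each ball in the final matching is therefore fake with probability $(1-b/K)^+$.

Let $o_k$ be the expected optimum for $k$ balls. It is nondecreasing in $k$, and deleting a random ball shows that $o_k/k$ is nonincreasing. Hence the expected weight of the real matched balls is at least
\[
c\,\E{o_K}-\E{o_K(1-b/K)^+}\ \ge\ \frac{o_b}{b}\Big(c\,\E{\min(K,b)}-\E{(K-b)^+}\Big).
\]
The claim follows from $\E{(K-b)^+}=\E{(b-K)^+}\le\sqrt b/2$.
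\end{proof}

From now on $\opt$ refers to the Poisson model. For a vector $x\in\R_+^Z$ of \emph{capacities}, consider the transportation problem
\begin{equation}\label{eq:lp}
V(x)=\max\Big\{\sum_{(y,z)\in E}w_{yz}g_{yz}\ :\ g\ge0,\quad \sum_z g_{yz}\le r_y\ \ \forall y,\quad \sum_y g_{yz}\le x_z\ \ \forall z\Big\}.
\end{equation}
Fix an order of the edges, and let $g(x)$ be the lexicographically largest optimal solution. It can be computed in polynomial time. The \emph{load} of bin $z$ is $\ell_z(x)=\sum_y g_{yz}(x)\le x_z$. Throughout, $X=(X_z)_{z\in Z}$ is a vector of independent exponential variables with mean one.

\begin{theorem}[D\"utting, Feldman and Molina \cite{DFM}]\label{thm:duality}
For every instance, $\E{V(X)}=\E{\opt}$.
\end{theorem}

To keep the paper self-contained we include a proof, different from the one in \cite{DFM}. It shows that the two problems have equally distributed prices. The prices on the matching side are the classical marginal-value prices of the assignment market \cite{Leonard}. Nothing from the proof is used later.

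\begin{proof}
Identify a ball with its weight vector $v\in\R^Z$, giving non-edges weight zero. Add independent Gaussian noise of variance $\epsilon^2$ to every coordinate of every ball. The balls now form a Poisson process on $\R^Z$ whose intensity $\nu$ has a smooth positive density. In \eqref{eq:lp}, let $\nu$ be the supply. Both sides of the identity change by $O(\epsilon)$ for a fixed instance, so it suffices to treat this case.

Add an option $0$ for dropping a ball, with $v_0=p_0=0$. Given prices $p\in\R_+^Z$, a ball $v$ \emph{demands} the options $z\in Z\cup\{0\}$ that maximize $v_z-p_z$. Let $m_z(p)$ be the $\nu$-mass of the balls that demand $z$, and let $W(p)$ be the $\nu$-integral of the weight of the demanded option. Let $c_{zz'}(p)>0$ be the intensity, per unit of $v_z-v_{z'}$, of the balls that demand both $z$ and $z'$. For distinct bins $z,z'$,
\begin{equation}\label{eq:jac}
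\frac{\partial m_z}{\partial p_{z'}}=c_{zz'},\qquad
\frac{\partial m_z}{\partial p_z}=-\sum_{z''\in Z\cup\{0\},\ z''\ne z}c_{zz''}.
\end{equation}

\emph{Prices in the transportation problem.} The dual objective $p\cdot X+\int\max_{z\in Z\cup\{0\}}(v_z-p_z)\,d\nu$ has gradient $X-m(p)$, and it is strictly convex by \eqref{eq:jac}. Its minimizer $Q$ on $\R_+^Z$ is characterized by $m_z(Q)\le X_z$ for all $z$, with equality when $Q_z>0$. By complementary slackness, $V(X)=W(Q)$. Fix $C\subseteq Z$, and consider the face of $\R_+^Z$ on which exactly the prices in $C$ are positive. On this face $p_C\mapsto m_C(p)$ is injective, by strict convexity. A change of variables shows that $Q$ has density
\begin{equation}\label{eq:density}
\exp\Big(-\sum_{z\in Z}m_z(p)\Big)\,\det\Big(-\frac{\partial m_z}{\partial p_{z'}}\Big)_{z,z'\in C}
\end{equation}
on the face.

\emph{Prices in the matching problem.} Let $P_z$ be the decrease in $\opt$ when bin $z$ is deleted. Adding a ball $v$ increases $\opt$ by $\max_z(v_z-P_z)$, and the new optimum gives $v$ the option that it demands at prices $P$. By the Mecke formula \cite[Chapter~4]{LP}, $\E{\opt}=\E{W(P)}$. It remains to show that $P$ also has density \eqref{eq:density}.

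A \emph{forest} on $C\subseteq Z$ is a map $\pi:C\to Z\cup\{0\}$ whose iterates lead out of $C$ from every starting point. A \emph{certificate} for prices $p$ that vanish outside $C$ consists of a forest $\pi$ and distinct arrived balls $v^z$, $z\in C$, such that $v^z$ demands both $z$ and $\pi(z)$, and every other arrived ball demands $0$.

If $p$ has a certificate, then $p=P$. Indeed, by linear programming duality the matching of each $v^z$ to $z$ is optimal, and deleting $z$ loses at least $p_z$. Moving the balls one step along the path $z,\pi(z),\pi^2(z),\dots$ loses exactly $p_z$.

Conversely, a certificate always exists. Fix an optimal matching, with set $C$ of full bins, and take dual optimal prices of maximum sum. Draw an arc from $z\in C$ to every other option demanded by its ball. If some bins had no path out of $C$, we could raise all their prices slightly and preserve dual optimality. So the arcs contain a forest. Almost surely this certificate is unique and $p_z>0$ on $C$, because any further tie is a nontrivial linear equation in the weights.

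For a fixed forest, the linear map from $p_C$ to $(p_z-p_{\pi(z)})_{z\in C}$ has determinant one. By the multivariate Mecke formula, $P$ therefore has density
\[
\exp\Big(-\sum_{z\in Z}m_z(p)\Big)\sum_{\pi}\prod_{z\in C}c_{z\pi(z)}(p)
\]
on the face of $C$. The first factor is the probability that no other ball demands a bin. By \eqref{eq:jac} and the matrix-tree theorem, the sum over forests is the determinant in \eqref{eq:density}.
\end{proof}

\section{An Optimal Algorithm with Free Disposal}\label{sec:disposal}

Theorem~\ref{thm:duality} suggests routing each ball according to $g(X)$. If $X$ is drawn afresh for every ball, then weight is routed at the right rate, but too many balls land in the same bin. We keep the distribution of the capacities and change only their dependence over time.

The algorithm maintains a vector $x(t)$ of capacities and resets $x_z$ whenever it sends a ball to $z$. Such resets occur at rate $\ell_z(x)$, which depends on the entire graph. We remove this dependence by adding \emph{idle resets}, which involve no ball, at rate $x_z-\ell_z(x)$. The details are in Algorithm~\ref{alg:renew}.

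\begin{algorithm}[ht]
\caption{Renewing Capacities}\label{alg:renew}
\begin{algorithmic}[1]
\item[{\bf Offline Phase:}]
\STATE Draw the capacities $x_z(0)$ independently from the exponential distribution with mean one.
\item[{\bf Online Phase:}]
\STATE Between resets, let every capacity grow according to $x_z'=1+x_z$.
\STATE When a ball of type $y$ arrives, send it to bin $z$ with probability $g_{yz}(x)/r_y$, and drop it with the remaining probability. If it is sent to $z$, reset $x_z$ to $0$. The bin keeps its heaviest ball.
\STATE Give each bin $z$ a private clock that rings at rate $x_z$. When it rings, reset $x_z$ to $0$ with probability $1-\ell_z(x)/x_z$.
\end{algorithmic}
\end{algorithm}

In the unweighted and vertex-weighted problems, a ball sent to a full bin is simply dropped. The capacity of the bin is still reset.

\begin{theorem}\label{thm:main}
For every graph, all rates and all nonnegative edge weights, Algorithm~\ref{alg:renew} satisfies
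\[
\E{\alg}\ge\big(1-e^{1-e}\big)\,\E{\opt}
\]
in the Poisson model with free disposal. It solves $b+n$ transportation problems in expectation.
\end{theorem}

The proof rests on a description of the process $x(t)$. Define
\[
S(\theta)=\exp\Big(-\int_0^\theta(e^s-1)\,ds\Big)=\exp\big(1+\theta-e^\theta\big),
\qquad\text{so that}\qquad
\int_\theta^\infty S(s)\,ds=\exp\big(1-e^\theta\big).
\]

\begin{lemma}\label{lem:stationary}
For every $t$, the vector $x(t)$ has the distribution of $X$. Moreover, given any history that ends with a reset of $z$ at time $t$, the probability that $z$ is not reset during $(t,1]$ is $S(1-t)$.
\end{lemma}

\begin{proof}
Given the past, bin $z$ is reset by a ball at rate $\sum_y r_y\cdot g_{yz}(x)/r_y=\ell_z(x)$, and by its clock at rate $x_z-\ell_z(x)$. Its total reset rate is thus $x_z$. Almost surely no two bins are reset together. The number of resets is finite, since $x_z(t)\le(1+x_z(0))e^t$.

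Let $\xi$ be the Markov process that grows according to $\xi'=1+\xi$ and jumps to zero at rate $\xi$. From any state, the time and the location of the next reset of $x$ have the same joint law as for $n$ independent copies of $\xi$. By induction on the resets, the coordinates of $x$ are independent copies of $\xi$.

If $\xi$ last jumped $\theta$ time units ago, then $\xi=e^\theta-1$. So the gap between two jumps exceeds $\theta$ with probability $S(\theta)$, which gives the second claim. The jumps form a renewal process with mean gap $\int_0^\infty S=1$ and age $\ln(1+\xi)$. The stationary distribution of the age has density $S$. Under this distribution,
\[
\P{\xi>u}=\int_{\ln(1+u)}^\infty S(s)\,ds=e^{-u}.
\]
This is the distribution of $x_z(0)$, which gives the first claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a ball \emph{final} if it is sent to a bin and that bin is not reset afterwards. Each bin has at most one final ball, and the ball that it keeps is at least as heavy. So $\alg$ is at least the total weight of the final balls.

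At time $t$, balls of type $y$ are sent to $z$ at rate $g_{yz}(x(t))$. By Lemma~\ref{lem:stationary}, such a ball is final with probability $S(1-t)$, whatever its type and whatever the other capacities are. Therefore
\[
\E{\alg}\ \ge\ \int_0^1\E{\sum_{(y,z)\in E}w_{yz}\,g_{yz}(x(t))}S(1-t)\,dt
\ =\ \E{V(X)}\int_0^1S(\theta)\,d\theta
\ =\ \Gamma\,\E{\opt},
\]
where the last step uses Theorem~\ref{thm:duality}.

The algorithm solves \eqref{eq:lp} only when a ball arrives or a clock rings. In expectation $b$ balls arrive, and each clock rings $\int_0^1\E{x_z(t)}dt=1$ time. Between these events the capacities and the clock rates are explicit functions of time.
\end{proof}

\begin{remark}
Lemma~\ref{lem:stationary} uses only the feasibility of $g(x)$. We may therefore round the capacities down to multiples of $\delta$ before solving \eqref{eq:lp}, at a cost of at most $n\delta\max_e w_e$. Also, a bin that may keep its $k$ heaviest balls can be replaced by $k$ copies, so the theorem extends to bins with integer capacities.
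\end{remark}

Combining the theorem with Proposition~\ref{prop:transfer} gives the result in the model of \cite{MOS}.

\begin{corollary}\label{cor:fixed}
In the known distribution model with arbitrary rates, there is a polynomial-time algorithm with ratio at least $\Gamma-b^{-1/2}$ for unweighted matching, for vertex-weighted matching, and for edge-weighted matching with free disposal.
\end{corollary}

\section{An Algorithm without Free Disposal}\label{sec:nodisposal}

Without free disposal a bin keeps the first ball that it accepts, so it must sometimes refuse a ball and wait for a better one.

\begin{theorem}\label{thm:nodisposal}
For edge-weighted matching without free disposal, there is a polynomial-time algorithm with ratio at least $0.7$ in the Poisson model, and at least $0.7-b^{-1/2}$ in the known distribution model.
\end{theorem}

The proof has three steps. We first show that the flow into a bin is arranged in layers, indexed by the capacity at which they appear. We then give an algorithm that is governed by a schedule for accepting these layers. Finally we construct the schedule. We write $(u,x_{-z})$ for the vector $x$ with $x_z$ replaced by $u$.

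\begin{lemma}\label{lem:monotone}
Fix $z$ and $x_{-z}$. For every $y$, the function $u\mapsto g_{yz}(u,x_{-z})$ is nondecreasing and continuous, and it vanishes at $0$. Moreover, $\ell_z(u,x_{-z})=\min(u,D)$ for some number $D=D_z(x_{-z})$.
\end{lemma}

\begin{proof}
Order the vectors in $\R^E$ first by weight and then lexicographically. This is a total order that respects addition and positive scaling, and $g(x)$ is the largest feasible vector.

Let $u<u'$, and put $g=g(u,x_{-z})$ and $g'=g(u',x_{-z})$. By flow decomposition, $g'-g$ is a sum of nonzero vectors $\delta$, each supported on an alternating simple path or cycle, with the following property. For $0<\theta\le1$, the vectors $g+\theta\delta$ and $g'-\theta\delta$ lie between $g$ and $g'$ on every edge and in the total at every vertex.

In particular $g'-\delta$ is feasible for $(u',x_{-z})$, so $\delta$ is positive in our order. Hence $g+\theta\delta$ is infeasible for $(u,x_{-z})$ for every $\theta\in(0,1]$. The only constraint that it can violate is the capacity of $z$. It follows that $z$ has load exactly $u$ in $g$, and that $\delta$ increases this load. So $\delta$ is a path ending at $z$, and it is positive on its only edge at $z$.

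This proves that $g'_{yz}\ge g_{yz}$ for all $y$, and that $g'=g$ whenever $\ell_z(u,x_{-z})<u$. Let $D$ be the common value of the load for $u>b$. For each $u$, the load is either $u\le D$ or $D<u$, so it equals $\min(u,D)$. The functions $g_{yz}(\cdot,x_{-z})$ are nonnegative and nondecreasing, and their sum is continuous and vanishes at $0$. Hence each of them is continuous and vanishes at $0$.
\end{proof}

An \emph{$\alpha$-schedule} consists of an absolutely continuous function $h:[0,1]\to\R_+$ with $h(0)=0$, and a measurable function $a(u,t)\in[0,1]$ that is nonincreasing and right-continuous in $u\ge0$, such that
\begin{align}
\int_0^\infty a(u,t)\,e^{-(u-h(t))^+}\,du&=h'(t)&&\text{for almost every }t,\label{eq:hazard}\\
\int_0^1 a(u,t)\,e^{-(h(t)-u)^+}\,dt&\ge\alpha&&\text{for every }u\ge0.\label{eq:cover}
\end{align}
Here $a(u,t)$ will be the probability of accepting layer $u$ at time $t$, and $e^{-h(t)}$ the probability that a bin is still open. A schedule does not depend on the instance.

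In Algorithm~\ref{alg:schedule} each bin is \emph{open} or \emph{closed}, and only open bins accept balls. To \emph{draw capacities} at time $t$ means the following. A bin that closed at time $s$ gets $x_z=h(s)$. An open bin gets $h(t)$ plus a fresh exponential variable with mean one.

\begin{algorithm}[ht]
\caption{Scheduled Acceptance}\label{alg:schedule}
\begin{algorithmic}[1]
\item[{\bf Offline Phase:}]
\STATE Fix an $\alpha$-schedule $(h,a)$, and declare all bins open.
\item[{\bf Online Phase:}]
\STATE When a ball of type $y$ arrives at time $t$, draw capacities $x$. Independently draw $\kappa\in[0,\infty]$ with $\P{\kappa>u}=a(u,t)$.
\STATE Choose bin $z$ with probability $g_{yz}(x)/r_y$. If $z$ is open, then with probability $g_{yz}(\min(x_z,\kappa),x_{-z})/g_{yz}(x)$ place the ball in $z$ and close $z$. In all other cases drop the ball.
\STATE Give each open bin $z$ a private clock that rings at rate $h'(t)$. When it rings, draw capacities $x$, and independently draw $u$ with density $a(u,t)e^{-(u-h(t))^+}/h'(t)$. Close $z$ if $\ell_z(u,x_{-z})<u$.
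\end{algorithmic}
\end{algorithm}

By Lemma~\ref{lem:monotone}, the acceptance probability in line 3 is at most one. The algorithm solves at most two transportation problems per ball and one per ring. The expected number of rings is at most $nh(1)$.

\begin{lemma}\label{lem:reduction}
With an $\alpha$-schedule, Algorithm~\ref{alg:schedule} places a ball of type $y$ in bin $z$ with probability at least $\alpha\,\E{g_{yz}(X)}$, for every edge $(y,z)$. Consequently $\E{\alg}\ge\alpha\,\E{\opt}$.
\end{lemma}

\begin{proof}
Condition on the history before time $t$, and let $z$ be open. The drawn capacity satisfies $\P{x_z>u}=e^{-(u-h(t))^+}$, and it is independent of $\kappa$ and of $D=D_z(x_{-z})$. By Lemma~\ref{lem:monotone}, balls close $z$ at rate
\[
\E{\min(x_z,\kappa,D)}=\E{\int_0^{D}a(u,t)\,e^{-(u-h(t))^+}du}.
\]
The clock closes $z$ exactly when $u>D$, so its closing rate is the same expression with the integral taken over $(D,\infty)$. By \eqref{eq:hazard}, the total rate is $h'(t)$, whatever the history.

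No two bins close together. Hence the closing times are independent, and each exceeds $t$ with probability $e^{-h(t)}$. By memorylessness, capacities drawn at time $t$ have the distribution of $X$, and almost surely $z$ is open if and only if $x_z>h(t)$.

Fix an edge $(y,z)$. By Lemma~\ref{lem:monotone} there is a finite measure $\mu$ on $\R_+$, without atoms, such that $\mu([0,u])=\E{g_{yz}(u,X_{-z})}$. It does not depend on $t$, and
\[
\E{g_{yz}(X)}=\int\P{X_z>u}\,d\mu(u)=\int e^{-u}\,d\mu(u).
\]
The expected rate at which the edge is used at time $t$ is
\[
\E{\I{X_z>h(t)}\,g_{yz}\big(\min(X_z,\kappa),X_{-z}\big)}
=\int a(u,t)\,e^{-\max(u,h(t))}\,d\mu(u).
\]
Write $\max(u,h)=u+(h-u)^+$, integrate over $t$, and apply \eqref{eq:cover}. The result is at least $\alpha\int e^{-u}d\mu(u)$, which is the first claim. Summing over the edges and applying Theorem~\ref{thm:duality} gives the second.
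\end{proof}

It remains to find a schedule. Condition \eqref{eq:cover} is hardest to meet for small $u$. We therefore accept every layer during the last $\alpha$ units of time, and give the low layers just enough of a head start.

\begin{lemma}\label{lem:schedule}
There is a $0.7$-schedule with $h(1)=\ln(10/3)$.
\end{lemma}

\begin{proof}
Put $\alpha=0.7$, $\tau=1-\alpha$ and $L=-\ln(1-\alpha)=1.20397\ldots$

\emph{The late phase.} For $t\in[\tau,1]$, set $a(u,t)=1$ and $h(t)=(1+L)e^{t-1}-1$. Then $h'=1+h$, which is \eqref{eq:hazard}. Also $h(1)=L$ and $h(\tau)=0.09446\ldots$ This phase contributes $\alpha-d(u)$ to \eqref{eq:cover}, where
\[
d(u)=\int_\tau^1\big(1-e^{u-h(t)}\big)^+dt .
\]
The deficit $d$ is continuous, strictly decreasing on $[0,L]$, and zero beyond $L$. For $0\le s\le d(0)$ define
\[
R(s)=\int_0^\infty\big(d(u)-s\big)^+e^{-u}\,du .
\]
This function is convex and decreasing, with $R(d(0))=0$. Using $h'=1+h$ and $e^{-L}=1-\alpha$, we get
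\begin{equation}\label{eq:R0}
R(0)=\int_\tau^1\Big(1-e^{-h(t)}\big(1+h(t)\big)\Big)dt=\alpha-\big(e^{-h(\tau)}-e^{-L}\big)=1-e^{-h(\tau)}.
\end{equation}

\emph{The early phase.} Let
\[
T=\int_0^{d(0)}\frac{ds}{1-R(s)}.
\]
We show below that $T<\tau$. For $t<\tau-T$, set $a=0$ and $h=0$. For $t\in[\tau-T,\tau)$, define $s(t)$ by $\tau-t=\int_0^{s(t)}ds/(1-R(s))$, and set
\[
e^{-h(t)}=1-R(s(t)),\qquad a(u,t)=e^{-\min(u,h(t))}\,\I{d(u)>s(t)}.
\]
The function $h$ is continuous at $\tau-T$ because $R(d(0))=0$, and at $\tau$ by \eqref{eq:R0}. The function $a$ is nonincreasing and right-continuous in $u$. Since $s'(t)=-e^{-h(t)}$, we have
\[
h'(t)=-R'(s(t))=\int_0^\infty\I{d(u)>s(t)}e^{-u}\,du=\int_0^\infty a(u,t)\,e^{-(u-h(t))^+}du,
\]
which is \eqref{eq:hazard}. The contribution of this phase to \eqref{eq:cover} is
\[
\int_{\tau-T}^{\tau}\I{d(u)>s(t)}e^{-h(t)}\,dt=\int_0^{d(0)}\I{d(u)>s}\,ds=d(u).
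\]
Thus \eqref{eq:cover} holds with equality for every $u$.

\emph{The bound on $T$.} Put $\psi(u)=d(u)e^{-u/2}$ and
\[
J=\int_0^{d(0)}R(s)\,ds=\frac12\int_0^\infty\psi(u)^2\,du .
\]
The graph of $R$ lies above its tangent at $s$, so $R(s)^2\le-2R'(s)\int_s^{d(0)}R$. Integrating by parts gives $\int R^2\le2R(0)J-2\int R^2$, that is, $\int R^2\le\frac23R(0)J$. By \eqref{eq:R0}, $R(0)/(1-R(0))=e^{h(\tau)}-1<0.1$. Since $1/(1-R)=1+R+R^2/(1-R)$, we obtain
\begin{equation}\label{eq:T}
T\le d(0)+J+\frac23\cdot\frac{R(0)}{1-R(0)}\,J\le d(0)+\frac{16}{15}J .
\end{equation}

The function $\psi$ is convex, because it is an integral of the convex functions $u\mapsto(e^{-u/2}-e^{u/2-h(t)})^+$. So it lies below its linear interpolant at any set of nodes. For $u\le L$ and $\bar u=\max(u,h(\tau))$, the substitution $dt=dh/(1+h)$ gives
\[
d(u)=\ln\frac{1+L}{1+\bar u}-e^{1+u}\big(E_1(1+\bar u)-E_1(1+L)\big),
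\qquad E_1(x)=\int_x^\infty\frac{e^{-s}}{s}\,ds .
\]
Evaluating this formula gives the following values.
\[
\begin{array}{l|ccccccc}
u&0&0.2&0.4&0.6&0.8&1.0&1.21\\\hline
d(u)\text{ to four places}&0.2904&0.2048&0.1325&0.0760&0.0348&0.0091&0\\
\text{upper bound on }\psi(u)&0.2905&0.1854&0.1086&0.0564&0.0234&0.0056&0
\end{array}
\]
On an interval of length $\Delta$, the square of a linear function with end values $\beta$ and $\gamma$ has integral $\Delta(\beta^2+\beta\gamma+\gamma^2)/3$. Summing over the six intervals gives $2J<0.01775$. Now \eqref{eq:T} yields $T<0.2905+0.00947<0.3=\tau$.
\end{proof}

Theorem~\ref{thm:nodisposal} follows from Lemmas~\ref{lem:reduction} and~\ref{lem:schedule} and Proposition~\ref{prop:transfer}.

\section{Comparison with the Upper Bounds}

Chierichetti et al.\ \cite{CGPV} proved that for every $\epsilon>0$ there are unweighted instances of the known distribution model, with $b$ arbitrarily large, on which no online algorithm has ratio above $\Gamma+\epsilon$. This sharpens the bound $0.823$ of \cite{MOS}. By Proposition~\ref{prop:transfer}, their bound also holds in the Poisson model. Unweighted instances are a special case of both weighted problems in Section~\ref{sec:disposal}, so we obtain the following.

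\begin{corollary}
For unweighted matching, vertex-weighted matching, and edge-weighted matching with free disposal, the optimal competitive ratio is $1-e^{1-e}$, and it is achieved in polynomial time. This holds exactly in the Poisson model, and as $b\to\infty$ in the known distribution model.
\end{corollary}

Without free disposal, Huang, Shu and Yan \cite{HSY} proved that no online algorithm is $0.703$-competitive. Theorem~\ref{thm:nodisposal} is therefore within $0.003$ of the optimum.

\section{Discussion}

We leave two questions open. The first is the exact ratio without free disposal. Our reduction asks for the same guarantee on every layer $u$, although an algorithm only needs it on average over the layers of each edge. Using this freedom might close the remaining gap.

The second is the term $b^{-1/2}$ in Corollary~\ref{cor:fixed}, which is of the same order as the error term in \cite{DFM}. We do not know whether the ratio $\Gamma$ can be achieved for every fixed $b$ with no error. Independent capacities cannot do this in our analysis. On the complete graph with $b$ bins, the optimum for exactly $b$ balls is $b$, while $\E{V(X)}=b-\Theta(\sqrt b)$.

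\end{document}
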